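\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Solitary finite-depth capillary-gravity waves with constant vorticity\\ and arbitrarily weak surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-dimensional steady waves on water of finite depth and constant vorticity, acted on by gravity and surface tension. A wave of supercritical speed is in resonance with capillary ripples, and is generally expected to carry them out to infinity. We prove that, if the vorticity is adverse and sufficiently strong, then for every sufficiently small positive surface tension there are nevertheless supercritical solitary waves that decay exponentially. The number of speeds at which they occur grows at least like the reciprocal of the surface tension. The waves overhang, and their amplitude is arbitrarily large compared with the depth: for any prescribed $N$, the fluid region can be taken close to a layer carrying a column of $N$ discs.
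\end{abstract}

\section{Introduction}
Both surface tension and vorticity allow a steady water wave to overhang. De Boeck \cite{dB} constructed global curves of periodic capillary-gravity waves with constant vorticity, in a formulation that restricts neither the geometry nor the amplitude, and this was extended to general vorticity in \cite{WW}. Such theorems leave open which large waves actually occur. For gravity waves with constant vorticity, overhanging periodic profiles have since been obtained in \cite{HW2,CH}. D\'avila, del Pino, Musso and Wheeler \cite{DPMW} constructed a solitary gravity wave shaped like a disc joined to a layer by a thin neck. Columns of several discs appear in computations \cite{VB,DH}, and their construction is left open in \cite{DPMW}.

For solitary waves, surface tension raises a more basic question. The known existence theories, with or without vorticity (cf., e.g., \cite{AK,GW1,GW2,HLTZ}), concern speeds at which no linear periodic wave travels. Solitary gravity waves are supercritical, and at a supercritical speed any positive surface tension creates a linear ripple travelling with the wave. It has long been asked whether a truly localised wave can survive this resonance. In the irrotational case one finds generalised solitary waves, which have very small ripples at infinity \cite{B,S1,L}. Sun \cite{S2} proved that the ripples of small waves cannot vanish when the Bond number is slightly below $1/3$, and the computations of \cite{CVL} point to the same conclusion for smaller Bond numbers. With constant vorticity, no localised wave was detected on the branches of generalised solitary waves computed in \cite{GMW}.

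We show here that for constant vorticity the answer is positive. Fix gravity, the depth, an integer $N\ge1$ and a sufficiently strong adverse vorticity. \emph{For every sufficiently small coefficient of surface tension $\hat\si>0$ there are at least $\mathrm{const}/\hat\si$ supercritical speeds at which an exponentially decaying solitary wave exists, with a profile close to a column of $N$ discs.} The precise statement is Theorem \ref{main}. To our knowledge these are the first exponentially localised solitary surface waves with constant (possibly zero) vorticity proved to exist in resonance with capillary ripples. The proof starts from gravity waves with $N$ discs. We construct these as well, since we need their nondegeneracy and their analytic continuation.

The mechanism is interference. The two sides of the top neck emit ripples that are exponentially small in the surface tension, and these cancel outside the top disc when a phase condition holds. Alfimov, Medvedeva and Pelinovsky \cite{AMP} proposed, for model equations, that a symmetric pair of complex singularities produces such cancellations. Baldom\'a, Guardia and Pelinovsky \cite{BGP} proved this for a fourth-order ordinary differential equation.

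Several other ideas are borrowed. Our formulation uses the Hopf differential of the stream function, as is done for Serrin's problem in \cite{CFM,HM}. The approximate solution is modelled on Crapper's conformal map, which also describes waves with constant vorticity \cite{HW1}. As in \cite{DPMW}, each neck is close to the exceptional domain of \cite{HHP}. The linear analysis follows the pattern used for towers of bubbles by Grossi and Pistoia \cite{GP}. Continuing a capillary boundary condition as a Riccati equation is a known device (cf.\ \cite{Ta}), and so is measuring an exponentially small effect at a complex turning point \cite{KS,CVB}.

The paper is arranged as follows. The problem and two reformulations are given in \S2. The gravity waves are constructed in \S3. In \S4 we add surface tension, at the cost of an artificial pressure near the crest. In \S5 we find when that pressure vanishes, and state and prove the main result.

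\section{The free boundary problem}
Let $\hat g,\hat h,\hat\si$ denote gravity, the depth at infinity and the coefficient of surface tension. Let $\gamma>0$ be the vorticity and $c>0$ the speed of the wave relative to the surface at infinity. Taking $c$ and $2c/\gamma$ as the units of velocity and length leaves the parameters
\begin{equation}\label{units}
h=\frac{\gamma\hat h}{2c},\qquad g=\frac{2\hat g}{\gamma c},\qquad\si=\frac{\gamma\hat\si}{2c^3}.
\end{equation}
We seek a domain $\Omega$ in the $(X,Y)$-plane, lying between the bed $\mathcal B=\{Y=-h\}$ and an embedded curve $\mathcal S$ of class $C^{2,\alpha}$, and a stream function $\psi$ such that
\begin{subequations}\label{form}
\begin{align}
\Delta\psi&=-2&&\text{in }\Omega,\\
\psi&=h-h^2&&\text{on }\mathcal B,\\
\psi&=0&&\text{on }\mathcal S,\\
|\nabla\psi|^2+2gY-2\si\kappa&=1&&\text{on }\mathcal S.
\end{align}
\end{subequations}
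Here $\kappa$ is the signed curvature of $\mathcal S$, traversed from left to right. A \emph{solitary wave} is a solution with $\mathcal S$ not flat, for which $Y|_{\mathcal S}$ and $\nabla(\psi+Y+Y^2)$ decay exponentially as $|X|\to\infty$.

The dispersion relation of the flow at infinity is
\begin{equation}\label{disp}
k\coth(hk)=2+g+\si k^2 .
\end{equation}
Throughout, $h$ lies in a compact interval $I\subset(0,1/2)$ and $g$ is small. Hence $2+g<1/h$, that is, the flow is supercritical, and \eqref{disp} has a positive root for every $\si>0$.

Fix $\beta\in(0,1]$ such that $k\coth(hk)\ne2$ for $|\im k|\le\beta$ and $h\in I$. Let $H^s_\beta$ be the space with norm $\|v\|_s=\|\cosh(\beta x)v\|_{H^s(\R)}$, and let $E^s$ be its subspace of real even functions. We put $\lambda=\pi/2h$, so that $\lambda>3\beta$. We also fix a smooth even function $\rho\ge0$, $\rho\not\equiv0$, supported in $1\le|x|\le2$.

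\subsection{A reformulation on the real line}
Let $\mathcal R_h=\{\xi\in\mathbb C:-h<\im\xi<0\}$. With $D=-i\partial_x$, put
$$\T=-i\tanh(hD),\qquad\K=\sech(hD),\qquad\text{so that}\quad\T^2=\K^2-1.$$
The kernel of $\T$ is $\mathrm{p.v.}\,\lambda/(\pi\sinh\lambda x)$. Both operators are bounded on $H^s_\beta$, and $\K$ is smoothing.

Each $u\in E^1$ is the real part, on $\R$, of a unique holomorphic function $f$ on $\mathcal R_h$ that is real on $\R-ih$ and vanishes at infinity. We have $\im f=-\T u$ on $\R$, $f=\K u$ on $\R-ih$, and
$$|f|\le C\|u\|_1e^{-\beta|\re\xi|},\qquad|f|\le\sup_\R|f|\qquad\text{on }\overline{\mathcal R_h},$$
the latter by reflection and the maximum principle. Moreover $f$ is \emph{symmetric}, meaning that $f(-\bar\xi)=\overline{f(\xi)}$.

Define $z=X+iY$ by $z'=e^f$ and $z(-ih)=-ih$. On the real axis the tangent angle, height and curvature of the image curve are
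$$\theta=-\T u,\qquad Y(x)=\int_{-\infty}^xe^u\sin\theta,\qquad\kappa=e^{-u}\theta'.$$
For an even function $P$ and $\nu\in\R$, put $q=(1-2gY+2P)^{1/2}$ and
\begin{equation}\label{Fdef}
\F(u,\nu;P)=q\T u'-2\sinh u+e^{-u}\big\{\K(e^{2\K u}-1)+\T(e^uq')\big\}+\nu\rho .
\end{equation}
Where $q>0$, this is a smooth map from $E^{s+1}\times\R\times E^{s+1}$ to $E^s$, for each integer $s\ge0$.

\begin{thm}\label{reform}
Let $u,P\in E^2$ and $\nu\in\R$ satisfy $\F(u,\nu;P)=0$, with $q>0$ on $\R$ and $\cos\theta>0$ on the support of $\rho$. Then $\nu=0$, and there is a symmetric holomorphic function $w$ on $\mathcal R_h$, real on $\R-ih$ and exponentially decaying, with
\begin{equation}\label{kin}
1+2Y+w=qe^{-i\theta}\quad\text{on }\R .
\end{equation}
If also $P=\si\kappa$, $u\ne0$, and $z|_\R$ is injective with $Y>-h$, then $z(\mathcal R_h)$ is the fluid domain of a solitary wave.
\end{thm}

\begin{proof}
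Let $G$ be holomorphic on $\mathcal R_h$, with $\im G=e^uq'$ on $\R$, $\re G=z'^2$ on $\R-ih$, and $G\to1$ at infinity. On $\R$, the expression in braces in \eqref{Fdef} is $\re G-1$. The equation therefore reads
$$e^{-u}G=e^u+q\theta'+iq'-\nu\rho .$$
Define $w$ by $iz'w'=G-z'^2$ and $w(-\infty)=0$. Then $w$ is real on $\R-ih$, while on $\R$
$$(1+2Y+w-qe^{-i\theta})'=i\nu\rho e^{-i\theta}.$$
Since $\theta$ is odd, the real number $w(+\infty)$ equals $i\nu\int\rho\cos\theta$. Hence $\nu=0$, and \eqref{kin}, the decay and the symmetry follow.

Under the further hypotheses $z$ is univalent, by the argument principle. On its image set
$$\psi=-Y-Y^2-\im\int_{-\infty}^\xi wz'\,d\xi,\qquad\text{so that}\quad-2i\partial_z\psi=1+2Y+w .$$
Then $\Delta\psi=-2$, and $\psi=h-h^2$ on $\mathcal B$. By \eqref{kin}, on $\mathcal S$ the gradient of $\psi$ is normal and has length $q$. This gives the two remaining conditions.
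\end{proof}

\subsection{A reformulation inside the fluid}
Suppose that \eqref{kin} holds with $P=\si\kappa+\Pi$, where $\Pi$ represents an applied pressure. For unknowns $y,U$ write
$$V=1+2y+w,\qquad B=1-2gy .$$
If $(y,U)=(Y,e^{-i\theta})$ on $\R$, then $V=qU$ and $U'=-i\kappa z'U^2$. Consequently, wherever $\Pi=0$,
\begin{equation}\label{ode}
2iy'=z'(1-U^2),\qquad2i\si U'=z'(V^2-BU^2).
\end{equation}
In general the term $-2\Pi z'U^2$ must be added on the right of the second equation. Once $z$ and $w$ are known, \eqref{ode} is an ordinary differential equation with holomorphic coefficients on the whole of $\mathcal R_h$.

\section{Gravity waves}
From now on $N\ge1$ is fixed, and all estimates are uniform for $h\in I$. In this section $C$ is independent of $g$. We put $L=\log(1/g)$, and $a\lesssim b$ means $a\le CL^Cb$.

Define
$$c_j=(N+1-j)g,\qquad a_1=\frac{c_1}2,\qquad b_j=\frac{c_ja_j}4,\qquad a_{j+1}=\frac{c_{j+1}b_j}4 .$$
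We call $a_1>b_1>\dots>a_N>b_N$ the \emph{scales}. The ratio of consecutive scales is comparable to $g$. The scale $a_j$ will describe the $j$th neck, whose size $c_j$ is proportional to the weight it carries, and $b_j$ will describe the $j$th disc. Put
$$\tau=\frac{\sinh\lambda\xi}{\lambda},\qquad z_0'=e^{f_0}=\prod_{j=1}^N\Big(\frac{i\tau+a_j}{i\tau+b_j}\Big)^2,\qquad f_0=u_0+i\theta_0\ \text{ on }\R .$$
Since $\re(i\tau)>0$ in $\mathcal R_h$ and $i\tau>0$ on $\R-ih$, the function $f_0$ is the extension of $u_0$ described in \S2.1.

\begin{thm}\label{grav}
For small $g>0$ there is $u_*\in\bigcap_sE^s$, depending continuously on $(h,g)$, such that
\begin{enumerate}
\item[(i)] $\F(u_*,0;0)=0$, and $|f_*-f_0|\lesssim g$ on $\overline{\mathcal R_h}$;
\item[(ii)] $\partial_{(u,\nu)}\F(u_*,0;0):E^{s+1}\times\R\to E^s$ is an isomorphism for each integer $s\ge0$;
\item[(iii)] $u_*$ defines a solitary wave with $\si=0$. As $g\to0$ its surface converges, in the Hausdorff distance, to the union of the line $Y=0$ and the unit circles centred at $(0,2j-1)$, $1\le j\le N$.
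\end{enumerate}
\end{thm}

For $N=1$, the existence of such a wave is the main theorem of \cite{DPMW}, where it is proved by a different method.

\subsection{Preliminary estimates}
Let $\omega(x)=\min\{1,|x|+b_N\}$ and
$$\|r\|_*=\|\omega^{1/2}r\|_0,\qquad\langle v\rangle=\|v\|_{L^\infty}+\|v\|_0 .$$
We write $r=O_*(g)$ when $\|r\|_*\lesssim g$. For $r\in H^0_\beta$ and $v\in H^1_\beta$,
\begin{equation}\label{basic}
\|r\|_{L^1}\le CL^{1/2}\|r\|_*,\qquad\|\T r\|_*\lesssim\|r\|_*,\qquad\langle v\rangle+\langle\T v\rangle\lesssim\|v'\|_* .
\end{equation}
The first bound is the Cauchy--Schwarz inequality. For the second, note that $\omega$ is Lipschitz, so the kernel of $\omega^{1/2}\T\omega^{-1/2}-\T$ is at most $Ce^{-2\beta|x-t|}(\omega(x)\omega(t))^{-1/2}$. Such a kernel has norm $O(L)$ on $H^0_\beta$. The third bound follows by integrating from infinity.

For a scale $s$, define on $\R$
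$$\vp_s=2\arctan(\tau/s),\qquad Q_s=\frac{2s}{\tau^2+s^2},\qquad p_s=\vp_s'=\tau'Q_s .$$
Then $\|p_s\|_*\le C$, $\tau Q_s=\sin\vp_s$ and $\theta_0=\sum_j(\vp_{a_j}-\vp_{b_j})$. Let $\Hi$ be the Hilbert transform in the variable $\tau\in\R$. Symmetrising the kernel of $\T$ gives
\begin{equation}\label{TH}
\T v=\Hi v\quad(v\text{ even}),\qquad\T(\tau'k)=\tau'\Hi k\quad(k\text{ odd}).
\end{equation}
In particular, on even functions $\T$ is the conjugation operator of the circle with coordinate $\vp_s\in(-\pi,\pi)$.

The scales were chosen so that $\prod_{i<j}(a_i/b_i)^2=c_j/2a_j$ and $\prod_{i\le j}(a_i/b_i)^2=2/b_j$. Partial fractions in $\tau^2$ therefore give
\begin{equation}\label{pf}
e^{u_0}=1+\sum_j(1+O(g^2))Q_{b_j},\qquad e^{-u_0}=\frac{b_N}2+\sum_j\frac{1+O(g^2)}{c_j}\,\tau^2Q_{a_j},
\end{equation}
where the $O(g^2)$ terms are constants. Also $1\le e^{u_0}\le1+a_1^2/\tau^2$. It follows that
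\begin{equation}\label{eu}
e^{u_0}=1+\sum_jp_{b_j}+O_*(g),\quad e^{-u_0}=1+O_*(g),\quad\langle\K u_0\rangle\le Cg,\quad\|e^{u_0}\phi\|_*\le C\langle\phi\rangle .
\end{equation}
Define $\vartheta$ by $e^{2u_0}=\vartheta\,(1+\tau'\sum_iQ_{b_i}^2)$. Comparing the other scales with $b_i$, we find
$$|\vartheta-1|+|\theta_0+\vp_{b_i}|\le C\min\{1,\ g|\tau|/b_i+gb_i/|\tau|\},$$
and hence
\begin{equation}\label{disc}
\int\big(|\vartheta-1|+|\theta_0+\vp_{b_i}|\big)\,d\vp_{b_i}\lesssim g .
\end{equation}

The next lemma expresses how the weight of the discs is transmitted to the necks. For odd $\phi$ put
$$\mathcal N\phi=ge^{-u_0}\T(e^{2u_0}\phi),\qquad M_i(\phi)=\frac1\pi\int\phi\sin\vp_{b_i}\,d\vp_{b_i}.$$

\begin{lem}\label{neck}
We have
$$\Big\|\mathcal N\phi-\sum_j\frac{p_{a_j}}{N+1-j}\sum_{i\ge j}M_i(\phi)\Big\|_*\lesssim g\langle\phi\rangle .$$
\end{lem}

\begin{proof}
Let $\langle\phi\rangle=1$, and split $e^{2u_0}$ as in the definition of $\vartheta$. The first term contributes $ge^{-u_0}\T(\vartheta\phi)=O_*(g)$.

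Now fix $i$, and write $b=b_i$ and $k=Q_b^2\vartheta\phi$. Consider the norm $[F]=b^{-1/2}\|(|\tau|+b)F\|_{L^2(d\tau)}$. Since $2\beta<\lambda$, we have $\|\tau'F\|_*\le C[F]$. For odd $F$ we have $\tau\Hi F=\Hi(\tau F)$, and so $[\Hi F]\le C[F]$. By scaling, $[k]\le C/b$ and $[\tau^2k]\le Cb$. Moreover
$$\tau^2\Hi k=m+\Hi(\tau^2k),\qquad m=\frac1\pi\int\tau k\,d\tau,$$
and $|m-M_i(\phi)|\lesssim g$ by \eqref{disc}. By \eqref{TH} and \eqref{pf}, the contribution of $k$ to $\mathcal N\phi$ is
$$\frac{gb_N}2\tau'\Hi k+\sum_j\frac{1+O(g^2)}{N+1-j}\,p_{a_j}\tau^2\Hi k .$$
The first term is $O_*(g)$. For $j>i$ we use $\tau^2Q_{a_j}\le2a_j$ to get $\|p_{a_j}\tau^2\Hi k\|_*\le Ca_j/b\le Cg$. For $j\le i$ we use $Q_{a_j}\le2/a_j$ to get $\|p_{a_j}(\tau^2\Hi k-m)\|_*\le Cb/a_j\le Cg$.
\end{proof}

\subsection{The linear problem}
The operator $\A_0=\T\partial_x-2+2\K^2$ has symbol $\tanh^2(hk)\,(k\coth(hk)-2)$. Its only zero in $|\im k|\le\beta$ is a double zero at the origin. The Fourier transform of an even function with integral zero also vanishes twice there. Hence
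\begin{equation}\label{A0}
(v,\nu)\mapsto\A_0v+\nu\rho\quad\text{is an isomorphism }E^1\times\R\to E^0 .
\end{equation}
We shall see that the derivative of $\F$ at $u_0$ is close to
$$\A(v,\nu)=\A_0v+\nu\rho-\sum_jp_{b_j}v-\sum_jp_{a_j}\big(v-m_j(v)\big),$$
where
$$m_j(v)=\frac1{N+1-j}\sum_{i\ge j}M_i\big(2v\sin\vp_{b_i}+\cos\vp_{b_i}\,\T v\big).$$
By \eqref{TH}, the $i$th summand is a bounded functional of $v\in L^2(d\vp_{b_i})$, and this functional vanishes at $\cos\vp_{b_i}$.

\begin{lem}\label{lin}
For small $g$, the operator $\A:E^1\times\R\to E^0$ is an isomorphism, and $\|v'\|_*+|\nu|\lesssim\|\A(v,\nu)\|_*$.
\end{lem}

\begin{proof}
It is enough to prove that $\langle v\rangle+|\nu|\le L^2\|\A(v,\nu)\|_*$. Indeed, the equation then bounds $\|\T v'\|_*$, and $v'=\K^2v'-\T(\T v')$. Surjectivity follows because $\A$ is a compact perturbation of \eqref{A0}.

Suppose, then, that along a sequence $g\to0$ we have $\langle v\rangle+|\nu|=1$, while $r=\A(v,\nu)$ satisfies $\|r\|_*\le L^{-2}$. List the scales as $s_1>\dots>s_{2N}$, with corresponding functions $p_i,\vp_i$. Put $v_i=v-m_j(v)$ if $s_i=a_j$, and $v_i=v$ otherwise. The $v_i$ are uniformly bounded, and
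\begin{equation}\label{Tv}
\T v'=\sum_ip_iv_i+r+r_0,\qquad\langle r_0\rangle\le C,\qquad\|r\|_{L^1}=o(1/L).
\end{equation}
In particular $\T v'$ is bounded in $L^1$.

We first identify $v$ at each scale. Let
$$\hat v_i(n)=\int v_i\cos n\vp_i\,d\vp_i,\qquad Z_{i,n}=\cos n\vp_i-(-1)^n .$$
By \eqref{TH}, $\T Z_{i,n}'=np_i\cos n\vp_i$. As $\T\partial_x$ is symmetric, $n\hat v_i(n)=\int Z_{i,n}\T v'$, whence $|\hat v_i(n)|\le C/n$ for $n\ge1$. For fixed $n$, up to an error $O(g)$ in $L^1(d\vp_k)$, the function $Z_{i,n}$ equals $0$ if $k<i$ and $1-(-1)^n$ if $k>i$. So \eqref{Tv} yields
$$(n-1)\hat v_i(n)=-(-1)^n\hat v_i(0)+(1-(-1)^n)\sum_{k>i}\hat v_k(0)+o(1/L).$$
The case $n=1$ gives $\hat v_i(0)=o(1/L)$, by downward induction on $i$. Then $\hat v_i(n)\to0$ for each $n\ge2$. Put $\alpha_i=\hat v_i(1)/\pi$ and $\eps_i=v_i-\alpha_i\cos\vp_i$. Using Parseval's identity, we have shown that
\begin{equation}\label{epsi}
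\int\eps_i^2\,d\vp_i\to0,\qquad\int\eps_i\,d\vp_i=o(1/L).
\end{equation}
By the observation preceding the lemma, $m_j(v)\to0$ for each $j$.

Next we show that $\tilde v=v-\sum_i\alpha_iZ_{i,1}$ tends to zero. It satisfies
$$\A_0\tilde v+\nu\rho=r_1:=\sum_ip_i\eps_i+r_2,\qquad r_2=r+O_*(g),$$
and $r_1\to0$ in the space $L^1(\cosh\beta x\,dx)+H^0_\beta$. Let $\Gamma(x)=\pi^{-1}\log\coth(\lambda|x|/2)$, whose Fourier transform is $\tanh(hk)/k$. The symbols of $\Gamma*$ and $1-\A_0\Gamma*$ are $O((1+|k|)^{-1})$ in $|\im k|\le\beta$, so both operators are bounded from that space to $H^0_\beta$. Applying \eqref{A0} to $\tilde v-\Gamma*r_1$, we obtain
$$\langle\tilde v-\Gamma*r_1\rangle+|\nu|+\|\Gamma*r_1\|_0\to0 .$$
Furthermore $\Gamma*r_1\to0$ uniformly. The Cauchy--Schwarz inequality gives $|\Gamma*r_2|\le CL^{3/2}\|r_2\|_*\to0$. Since $|x\Gamma'(x)|\le C$ and $p_i(t)\le Cs_i/(t^2+s_i^2)$, we have
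$$\int\big(\Gamma(x-t)-\Gamma(|x|+s_i)\big)^2p_i(t)\,dt\le C,\qquad\Gamma(|x|+s_i)\le CL,$$
so \eqref{epsi} gives $\Gamma*(p_i\eps_i)\to0$ uniformly. Thus $\langle\tilde v\rangle+|\nu|\to0$.

Finally, average $v=\tilde v+\sum_k\alpha_kZ_{k,1}$ against $d\vp_i$. This gives $\alpha_i+2\sum_{k<i}\alpha_k\to0$ for each $i$, so every $\alpha_i$ tends to zero. Hence $\langle v\rangle+|\nu|\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grav}]
When $P=0$ we have $q'=-ge^u\sin\theta/q$. With $u=u_0+v$, therefore,
\begin{equation}\label{F0}
\F=q\T u'-2\sinh u+e^{-u}\K(e^{2\K u}-1)-e^{-v}\mathcal N\big(e^{2v}q^{-1}\sin\theta\big)+\nu\rho .
\end{equation}
Use the norm $\|v'\|_*+|\nu|$ on the domain and $\|\cdot\|_*$ on the range, and work in the ball of radius $g^{1/2}$. By \eqref{basic} and \eqref{eu}, the function $Y$ and its first two derivatives with respect to $v$ are $\lesssim1$ in $L^\infty$. So $q-1$ and its first two derivatives are $\lesssim g$. Lemma \ref{neck} gives $\|\mathcal N\phi\|_*\le C\langle\phi\rangle$. Differentiating \eqref{F0} term by term, we conclude that $\|D^2\F\|\lesssim1$ on the ball.

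At $(v,\nu)=0$, \eqref{disc} gives $|M_i(\sin\theta_0)+1|\lesssim g$. Up to $O_*(g)$, the first four terms of \eqref{F0} are thus
$$\sum_j(p_{b_j}-p_{a_j}),\qquad-\sum_jp_{b_j},\qquad0,\qquad\sum_jp_{a_j},$$
and so $\F(u_0,0;0)=O_*(g)$. Up to operators of norm $\lesssim g$, their derivatives in the direction $v$ are
$$\T v',\qquad-\Big(2+\sum_jp_{b_j}\Big)v,\qquad2\K^2v,\qquad v\,\mathcal N(\sin\theta_0)-\mathcal N(2v\sin\theta_0-\cos\theta_0\,\T v).$$
By Lemma \ref{neck} and \eqref{disc}, it follows that $\|D\F(u_0,0;0)-\A\|\lesssim g$.

Lemma \ref{lin} and the contraction principle now give a unique zero $(v,\nu)$ in the ball. It satisfies $\|v'\|_*+|\nu|\lesssim g$, and $D\F$ is invertible there. The bound on $f_*-f_0$ follows from \eqref{basic}. Only the first term of \eqref{F0} loses a derivative, and $u'=\K^2u'-\T(\T u')$. Bootstrapping in the equation and in its linearisation gives $u_*\in\bigcap_sE^s$ and (ii). Continuity in $(h,g)$ follows from uniqueness and the Implicit Function Theorem. On the support of $\rho$ we have $|\theta|\lesssim g$, so $\nu=0$ by Theorem \ref{reform}.

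It remains to prove (iii). For $x\ge0$ we have $\theta_0\le0$ and
$$\pi+\theta_0=\vp_{a_1}+\sum_{j<N}(\vp_{a_{j+1}}-\vp_{b_j})+(\pi-\vp_{b_N}).$$
This sum of nonnegative terms is at least $C^{-1}(\tau/a_j+b_j/\tau)$ for $b_j\le\tau\le a_j$, and at least $C^{-1}$ outside these intervals. So it is always at least $C^{-1}g^{1/2}$. Since $|\theta-\theta_0|\lesssim g$, the tangent angles on $[0,\infty)$ lie in an interval of length less than $\pi$. Hence $z$ is injective on $[0,\infty)$. Also $\sin\theta_0\le0$ there, so $-Y\le\int e^u|\theta-\theta_0|\lesssim g$, and the surface lies above the bed.

By symmetry, $z$ is injective on $\R$ once we know that $X(x)>0$ for $x>0$. For $x\le2a_1$, integrate from the imaginary axis along $\xi=-ixe^{it}$:
$$X(x)=\re\int_0^{\pi/2}i\xi z'(\xi)\,dt .$$
Let $s$ be the scale for which $|\log(x/s)|$ is least, and put $\eta=i\xi/s$. On the arc, $i\xi z'$ is a positive constant times $(\eta+2+\eta^{-1})^{\pm1}(1+o(1))$, uniformly as $g\to0$. We have $|\arg(\eta+2+\eta^{-1})|\le t$, and the modulus varies by a factor of at most $2$. So $X(x)>0$. For $x\ge2a_1$ we have $|\theta_0|\le2\arctan\frac12$, so $X'>0$. Theorem \ref{reform} now gives a solitary wave.

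Lastly, \eqref{basic}, \eqref{eu} and \eqref{disc} show that $z'-1-\sum_jp_{b_j}e^{-i\vp_{b_j}}\to0$ in $L^1(0,\infty)$. In the limit, the right half of the surface therefore descends along $N$ successive unit semicircles and then follows the line $Y=0$.
\end{proof}

\section{Forced capillary-gravity waves}
Let $(h,g)$ now range over $I\times J$, where $J$ is a compact interval of small positive numbers. Constants may depend on $J$ but not on $\si$. Put
$$\rho_\si(x)=\si^{-1}\rho(x/\si^2),\qquad\text{so that}\quad\|\rho_\si\|_0\le C,\quad\|\rho_\si\|_1\le C\si^{-2}.$$

\begin{thm}\label{forced}
For small $\si>0$ there are $u,P\in E^2$ and $\mu\in\R$, depending continuously on $(h,g,\si)$, such that
$$\F(u,0;P)=0,\qquad P=\si\kappa+\mu\rho_\si,\qquad\|u-u_*\|_2+\|P\|_2\le C\si .$$
\end{thm}

\begin{proof}
By Theorems \ref{grav}(ii) and \ref{reform}, the equation $\F=0$ defines a smooth map $P\mapsto u(P)$ near $0$ in $E^s$, for each $s\ge2$, with $\nu=0$. The curvature is then a smooth map $\kappa:E^s\to E^{s-1}$. Only finitely many values of $s$ will be needed. Put $P_0=0$ and $P_{j+1}=\si\kappa(P_j)$. By induction, $\|P_j\|_s\le C\si$ and $\|P_{j+1}-P_j\|_s\le C\si^{j+1}$ for fixed $j$ and $s$. We linearise at $P_8$, and write $\Lo=D\kappa(P_8)$.

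We first find the structure of $\Lo$. Say that an operator has order $m$ if it is bounded from $H^{s+m}_\beta$ to $H^s_\beta$ for the integers $s,s+m\ge0$ in use, uniformly in $\si$. Write $\equiv$ for equality modulo operators of order $-1$. All coefficients below are smooth and tend exponentially to a constant. Their commutators with $\T$ have smooth, exponentially decaying kernels, and so are of order $-2$.

Let a dot denote the derivative in the direction $\dot P=p$. In the linearisation of $\F=0$, the terms containing derivatives of $\dot u$ or $p$ are $q\T\dot u'+e^{-u}\T(e^uq^{-1}p')$. They cancel, up to order zero, when $\dot u$ is replaced by $-p/q^2$. Hence $\partial_u\F\,(\dot u+p/q^2)$ is of order zero in $p$. By Theorem \ref{grav}(ii), which persists at $P_8$,
$$\dot u\equiv-p/q^2,\qquad\dot\theta\equiv q^{-2}\T p,\qquad\dot q\equiv p/q .$$
Now $\F=0$ can be written as
$$q\kappa=e^{-2u}\big\{1+\K(e^{2\K u}-1)+\T(e^uq')\big\}-1,\qquad qq'=P'-ge^u\sin\theta .$$
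Differentiating these identities gives
\begin{equation}\label{Lform}
\Lo\equiv(\mathsf a\partial_x+\mathsf c)\T+\mathsf b,\qquad\mathsf a=e^{-u}q^{-2}>0 .
\end{equation}
The coefficients are real, $\mathsf a$ and $\mathsf b$ are even, and $\mathsf c$ is odd and decays exponentially.

Next, given $r\in E^0$, we solve
\begin{equation}\label{linP}
(1-\si\Lo)p-\mu\rho_\si=r .
\end{equation}
For complex $\phi$ with $\phi(-x)=\overline{\phi(x)}$, the function $\mathcal J\phi=\re\phi+\T\im\phi$ is real and even. Since $\T\mathcal J\phi-\mathcal J(i\phi)=\K^2\im\phi$, \eqref{Lform} gives
$$\Lo\mathcal J=\mathcal J\big(i(\mathsf a\partial_x+\mathsf c)+\mathsf b\big)+\mathcal Q,$$
with $\mathcal Q$ real-linear and of order $-1$. We are thus led to the equation
\begin{equation}\label{scalar}
(1-\si\mathsf b)\phi-i\si(\mathsf a\phi'+\mathsf c\phi)=r+\mu\rho_\si .
\end{equation}
For $x\le0$ its decaying solution is
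$$\phi(x)=\frac i\si\int_{-\infty}^x\exp\Big(-\int_t^x\frac{i(1-\si\mathsf b)+\si\mathsf c}{\si\mathsf a}\Big)\frac{r(t)+\mu\rho_\si(t)}{\mathsf a(t)}\,dt,$$
in which the exponential is uniformly bounded. As $\si\to0$, the coefficient of $\mu$ in $\phi(0)$ tends to a nonzero imaginary number. So there is a unique real $\mu$ with $\im\phi(0)=0$, and $\phi$ then extends by symmetry to a solution of \eqref{scalar} on $\R$. Young's inequality and the equation give
$$|\mu|+\|\phi\|_0+\si\|\phi\|_1\le C\si^{-1}\|r\|_0 .$$
The function $p=\mathcal J\phi+\si\mathcal Q\phi$ satisfies \eqref{linP} with the error $-\si^2\Lo\mathcal Q\phi$, whose $E^0$ norm is at most $C\si\|r\|_0$. A Neumann series removes this error. We obtain a linear solution operator $r\mapsto(p,\mu)$ for \eqref{linP}, with $|\mu|+\si\|p\|_1\le C\si^{-1}\|r\|_0$. If $r\in E^1$, we may solve \eqref{linP} for $\si\mathsf a\T p'$, using \eqref{Lform}, and deduce that
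$$\|p\|_2\le C\si^{-4}\|r\|_1 .$$
By its construction, the solution operator depends continuously on $(h,g,\si)$.

Finally, $P=P_8+p$ satisfies $P=\si\kappa(P)+\mu\rho_\si$ exactly when \eqref{linP} holds with
$$r=P_9-P_8+\si\big(\kappa(P_8+p)-\kappa(P_8)-\Lo p\big).$$
Here $\|r\|_1\le C\si^9+C\si\|p\|_2^2$, with the corresponding Lipschitz bound. The contraction principle applies in the ball $\|p\|_2\le\si^4$ and completes the proof.
\end{proof}

\section{Solitary capillary-gravity waves}
The wave of Theorem \ref{forced} solves \eqref{form} whenever $\mu=0$. We shall find the zeros of $\mu$ by continuing \eqref{ode} into the fluid. Two lemmas are needed before the main result.

\subsection{The turning point}
Starred quantities refer to the gravity wave. On the real axis they satisfy \eqref{ode} with $\si=0$, that is,
\begin{equation}\label{slow}
2iy_*'=z_*'(1-V_*^2/B_*),\qquad U_*=V_*/\sqrt{B_*}.
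\end{equation}
Introduce the phase
$$\chi(\xi)=\int_0^\xi z_*'B_*U_*\,d\xi .$$
On the real axis $\chi'=q_*^2e^{u_*}>0$, so $\chi$ can be used there as the independent variable.

\begin{lem}\label{turn}
For small $g$ there is $\chi_0\in\mathbb C$, continuous in $(h,g)$, with
$$\ell:=-\re\chi_0\to\pi,\qquad g^{-1}\im\chi_0\to-1\qquad\text{as }g\to0,$$
such that $\xi,y_*,U_*$ continue holomorphically, as functions of $\chi$, from the negative real axis to the slit half-strip
$$\Sigma=\{\re\chi\le0,\ -\tfrac32g\le\im\chi\le0\}\setminus\{\chi_0-it:t\ge0\}.$$
Moreover:
\begin{enumerate}
\item[(i)] $\xi\in\mathcal R_h$ when $\im\chi<0$, and $B_*$ is close to $1$. When $\re\chi=0$, the values $i\xi,y_*,U_*$ are real.
\item[(ii)] As $\chi\to\chi_0$, $\xi$ tends to a point $\xi_0\in\mathcal R_h$. Near $\xi_0$, the functions $y_*,U_*,\chi$ are holomorphic in $\xi$, and $U_*$ has a simple zero at $\xi_0$.
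\item[(iii)] With constants locally uniform in $g>0$, $|U_*|^2$ is comparable to $\min\{1,|\chi-\chi_0|\}$ on $\Sigma$, $\xi-\chi$ is bounded, and $y_*$ and $U_*-1$ are $O(e^{\beta\re\chi})$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to take an arbitrary sequence $g\to0$, with points $x=x(g)\le0$, and to construct, along a subsequence, the continuation near the vertical segment of $\Sigma$ below $\chi(x)$. These local continuations fit together because they agree on the real axis.

We shall work on convex sets containing $x$ whose diameter in the metric $|z_*'||d\xi|$ is $O(g)$. By \eqref{kin} and the maximum principle, $w_*$ is bounded independently of $g$. On such a set, therefore, \eqref{slow} has a holomorphic solution $y_*=Y_*(x)+O(g)$, for which $B_*\to1$ and $U_*$ is bounded. By the two-constants theorem, the limit of $U_*$ is determined by the limit of its boundary values $e^{-i\theta_*}$. After passing to a subsequence there are two cases.

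Suppose first that $|x|/a_j$ tends to $0$ or $\infty$ for every $j$. Then \eqref{pf} gives $ge^{-u_0(x)}=o(\omega(x))$. Put $\hat\xi=e^{u_*(x)}(\xi-x)/g$. On bounded sets of $\hat\xi$ we have $|f_0'|\le C/\omega(x)$, so Theorem \ref{grav}(i) gives $z_*'/z_*'(x)\to1$. It follows that $U_*e^{i\theta_*(x)}\to1$, and that $(\chi-\chi(x))/g\to\hat\xi$ in $C^1$. Inverting this map gives the continuation, and $U_*$ does not vanish on it.

Suppose instead that $|x|$ is comparable to some $a_j$. Put $\eta=i\xi/a_j$. On compact subsets of $\{\re\eta>0\}\cup\{\re\eta=0,\ \im\eta<0\}$, we find successively that
$$\frac{2a_j}{c_j}z_*'\to\Big(1+\frac1\eta\Big)^2,\qquad U_*\to\frac{\eta-1}{\eta+1},\qquad\frac{\chi-\chi(-a_j)}{c_j}\to-\frac i2\Big(\eta+\frac1\eta\Big).$$
The last function maps the quadrant $\re\eta>0>\im\eta$ conformally onto the lower half-plane slit along $-i[1,\infty)$. If $j<N$, then $c_j\ge2g$ and the slit lies below $\Sigma$, so we may again invert.

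If $j=N$, then $c_N=g$. Hurwitz's theorem gives a simple zero $\xi_0$ of $U_*$ with $i\xi_0/a_N\to1$, and we put $\chi_0=\chi(\xi_0)$. A holomorphic branch of $(2i(\chi-\chi_0)/g)^{1/2}$ converges to the univalent function $\eta^{1/2}-\eta^{-1/2}$. Inverting it gives the continuation up to both sides of the slit, together with (ii). Also $g^{-1}\im\chi_0\to-1$, and by \eqref{eu}
$$\ell=\int_{-a_N}^0q_*^2e^{u_*}\,dx+o(1)\to\pi .$$
The zero $\xi_0$ is simple, so it depends continuously on $(h,g)$.

The reality in (i) follows from symmetry. For fixed $g$, both $w_*$ and $z_*'-1$ are $O(e^{\beta\re\xi})$. Gronwall's inequality on vertical segments then gives the behaviour at infinity in (iii). The remainder of (iii) follows from (ii).
\end{proof}

\subsection{Two solutions without ripples}
Let $(h,g)\in I\times J$ again, and let $z,w$ belong to the wave of Theorem \ref{forced}. By \eqref{kin}, on $\overline{\mathcal R_h}$,
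\begin{equation}\label{coef}
|z'-z_*'|+|w-w_*|\le C\si,\qquad|w'|\le C,\qquad|z'-1|+|w|\le Ce^{-\beta|\re\xi|}.
\end{equation}
We study \eqref{ode} with these coefficients, using $\chi\in\Sigma$ as the variable.

Let $R$ be a large constant, to be fixed below, and put $\chi_1=\chi_0+iR\si$ and $\Lambda=\log(1/\si)$. Consider the polygonal paths with successive vertices
\begin{align*}
\mathcal P^-&:\quad-3\Lambda/\beta-\tfrac32ig,\qquad\chi_1-\tfrac g8(1+i),\qquad\chi_1,\qquad0;\\
\mathcal P^0&:\quad-\tfrac32ig,\qquad\chi_1+\tfrac g8(1-i),\qquad\chi_1 .
\end{align*}
Along each of them $\im\chi$ increases. Let $\mathcal D^-,\mathcal D^0\subset\Sigma$ be the closed regions swept out by the vertical segments joining these paths to the real axis. Both regions contain the segment $[\chi_1,0]$, and both are at distance at least $R\si/2$ from $\chi_0$.

The first solution comes from $-\infty$. For $W=(y,U-1)$, the system \eqref{ode} has the form
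$$W'=i\begin{pmatrix}0&1\\-(2+g)/\si&1/\si\end{pmatrix}W+\si^{-1}O\big(e^{\beta\re\xi}+|W|^2\big),$$
where the last term has Lipschitz constant $\si^{-1}O(e^{\beta\re\xi}+|W|)$. The real matrix has real eigenvalues near $2+g$ and $1/\si$, with uniformly independent eigenvectors. So the linear flow is uniformly bounded along horizontal lines. Integrating from $-\infty$, the contraction principle gives a holomorphic solution $W=O(\si^{-1}e^{\beta\re\xi})$ in the part of $\overline{\mathcal R_h}$ where $e^{\beta\re\xi}\le C\si^3$. Call it $(y^-,U^-)$. By uniqueness it equals $(Y,e^{-i\theta})$ on the real axis there. At the first vertex of $\mathcal P^-$ it satisfies $W=O(\si^2)$.

The second solution, $(y^0,U^0)$, depends on a parameter $t\in[-1,1]$. It is defined by the initial values
\begin{equation}\label{init}
y=y_*+t\si^{3/4},\qquad U=V/\sqrt B\qquad\text{at }\chi=-\tfrac32ig .
\end{equation}
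On the imaginary axis, \eqref{ode} is a real system in the variable $\im\xi$. Hence this solution is real there.

\begin{lem}\label{track}
If $R$ is large enough, the following hold for small $\si$.
\begin{enumerate}
\item[(i)] The two solutions extend to $\mathcal D^-$ and $\mathcal D^0$ respectively, and there
\begin{equation}\label{close}
|y-y_*|\le C\si^{3/4},\qquad\Big|\frac U{U_*}-1\Big|\le\eps(\chi):=C\si^{1/6}+\frac{C\si}{|\chi-\chi_0|}.
\end{equation}
\item[(ii)] Let $(\Delta_y,\Delta_U)$ be the difference of two of these solutions on one of the segments $[\chi_1,0]$ or $[-\frac32ig,0]$. If $|\Delta_y|\le\si^{1/2}|\Delta_U|$ at $\chi=0$, then this holds along the whole segment, and there
\begin{equation}\label{fast}
\si\frac{d\Delta_U}{d\chi}=\big(i+O(\eps)\big)\Delta_U .
\end{equation}
\item[(iii)] There is exactly one $t\in[-1,1]$ with $y^0(0)=Y(0)$, and it is continuous in $(h,g,\si)$.
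\end{enumerate}
\end{lem}

\begin{proof}
(i) Each point of the region is reached by following the polygon and then moving vertically upwards. Along such a path $d\im\chi\ge\varsigma|d\chi|$. Here $\varsigma$ is comparable to $1/\Lambda$ on the first side of $\mathcal P^-$. Everywhere else it can be taken to be a constant $\varsigma_0>0$, independent of $R$ and $\si$. Put
$$\delta=y-y_*,\qquad\varrho=\frac U{U_*}-1,\qquad K=\frac{U'}{z'}=\frac{V^2-BU^2}{2i\si}.$$
Initially $\delta$ and $\varrho$ are $O(\si^{3/4})$, and $K=O(\si)$.

Suppose that $|\delta|\le\si^{2/3}$ and $|\varrho|\le\varsigma/4$ on an initial part of the path. Since $|V_*|\ge C^{-1}\si^{1/2}$, \eqref{coef} gives $V/V_*=1+O(\si^{1/6})$. From $BU^2=V^2-2i\si K$, from the derivative of this identity, and from the first equation of \eqref{ode}, we obtain in turn
\begin{align}
|\varrho|&\le C\si^{1/6}+C\si|K|/|U_*|^2,\label{T1}\\
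\si\frac{dK}{d\chi}&=i\big(1+\varrho+O(\si^{2/3})\big)K+O(1),\label{T2}\\
\frac{d\delta}{d\xi}&=\alpha\delta+O(\si+\si|K|),\qquad\alpha=iz_*'\Big(\frac{2V_*}{B_*}+\frac{gV_*^2}{B_*^2}\Big).\label{T3}
\end{align}
In \eqref{T2} we used $|U|+|V|\le C|U_*|$. The constants do not depend on $R$.

By \eqref{T2}, $\si\,d|K|\le(C-\frac12\varsigma|K|)|d\chi|$. So $|K|\le C\Lambda$ throughout. Moreover $|K|\le C$ in a fixed neighbourhood of $\chi_0$, because to enter it the path must first travel a fixed distance with $\varsigma=\varsigma_0$. Now \eqref{T1} and Lemma \ref{turn}(iii) give the second bound in \eqref{close}.

Next, $\alpha=i(2+g)+O(e^{\beta\re\xi})$, so $\re\int\alpha\,d\xi$ is bounded on every part of the path. The path has length $O(\Lambda)$ in the $\xi$-plane. Hence \eqref{T3} gives
\begin{equation}\label{delta}
\delta=\delta_{\rm initial}\exp\Big(\int\alpha\,d\xi\Big)+O(\si\Lambda^2).
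\end{equation}
For large $R$ and then small $\si$, these estimates improve on both of our assumptions. They therefore hold along the whole path. By the monodromy theorem the solutions are holomorphic inside the regions, and by the equation they are $C^1$ up to the boundary.

(ii) Subtracting the equations and using (i), we find
$$\frac{d\Delta_y}{d\chi}=O(1)\Delta_U,\qquad\si\frac{d\Delta_U}{d\chi}=\big(i+O(\eps)\big)\Delta_U+O(1)\Delta_y .$$
Fix $R$ so large that the $O(\eps)$ term is at most $\varsigma_0/2$. Moving down the segment from $0$, we have
$$d|\Delta_y|\le C|\Delta_U||d\chi|,\qquad\si\,d|\Delta_U|\ge\big(\tfrac12\varsigma_0|\Delta_U|-C|\Delta_y|\big)|d\chi| .$$
For small $\si$ these inequalities preserve the cone $|\Delta_y|\le\si^{1/2}|\Delta_U|$, and \eqref{fast} follows.

(iii) On the imaginary axis $\alpha\,d\xi$ is real. Also $Y(0)-y_*(0)=O(\si)$. By \eqref{delta}, $y^0(0)-Y(0)$ thus has opposite signs at $t=\pm1$, and so has a zero. For the difference of the solutions belonging to two zeros, (ii) gives $|\Delta_y|\le\si^{1/2}|\Delta_U|$ at $-\frac32ig$. But \eqref{init} gives $|\Delta_U|\le C|\Delta_y|$ there, so the two zeros coincide. Continuity follows from uniqueness.
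\end{proof}

\subsection{The main result}

\begin{thm}\label{main}
Let $N\ge1$ and let $I\subset(0,1/2)$ be a compact interval. There are $g_0>0$ and a continuous function $\ell>0$ on $I\times(0,g_0)$, with $\ell\to\pi$ uniformly as $g\to0$, having the following property. For each compact interval $J\subset(0,g_0)$ there are $\si_0>0$ and a continuous function $\Phi:I\times J\times(0,\si_0)\to\R$, with
$$\si\Phi(h,g,\si)\to\ell(h,g)\quad\text{uniformly as }\si\to0,$$
such that \eqref{form} has a symmetric, supercritical, exponentially decaying solitary wave whenever $\Phi(h,g,\si)\in\pi\mathbb Z$. This wave satisfies $\|u-u_*\|_2\le C\si$, where $u_*$ is the gravity wave with $N$ discs of Theorem \ref{grav}. In particular:
\begin{enumerate}
\item[(i)] For each $h\in I$ and $g\in(0,g_0)$, such waves exist along a strictly decreasing sequence $\si_n$ with $n\si_n\to\ell(h,g)/\pi$.
\item[(ii)] Let $1<k_1<k_2$, and fix $\hat g,\hat h,\gamma>0$ with $\gamma^2\hat h/\hat g$ sufficiently large, depending only on $N,k_1,k_2$. There is $C_0>0$ such that, for every sufficiently small $\hat\si>0$, such waves exist at no fewer than $C_0/\hat\si$ distinct speeds $c\in[k_1\gamma\hat h,k_2\gamma\hat h]$.
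\end{enumerate}
\end{thm}

\begin{rem}
The ratio of the height of these waves to the depth is close to $2N/h$. Ripples on the gravity wave have local wave number close to $q_*^2/\si$, so $\ell/\si$ is, to leading order, the phase that they gain between the top neck and the crest.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\ell$ from Lemma \ref{turn} and $t$ from Lemma \ref{track}(iii), and put
$$\Delta_y=y^--y^0,\qquad\Delta_U=U^--U^0\qquad\text{on }[\chi_1,0].$$
All limits below are taken as $\si\to0$, and are uniform on $I\times J$.

We first relate $\Delta_U(0)$ to $\mu$. On the negative real axis let $\tilde y=Y-y^-$ and $\tilde U=e^{-i\theta}-U^-$. Both vanish for $x\le-2\si^2$. On $[-2\si^2,0]$, by \S2.2,
$$\tilde y'=O(|\tilde U|),\qquad\tilde U'=\si^{-1}O(|\tilde y|+|\tilde U|)+i\mu\si^{-1}\rho_\si z'e^{-2i\theta}.$$
Gronwall's inequality gives $\tilde y(0)=O(\si^2|\mu|)$ and $\tilde U(0)=i\mu(C_1+o(1))$, where $C_1=z_*'(0)\int_{-\infty}^0\rho>0$. Now $\theta(0)=0$, $U^0(0)$ is real and $y^0(0)=Y(0)$. Therefore
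\begin{equation}\label{crest}
\im\Delta_U(0)=-\mu\,(C_1+o(1)),\qquad|\Delta_y(0)|\le C\si^2|\Delta_U(0)| .
\end{equation}
Thus $\mu=0$ exactly when $\Delta_U(0)$ is real, and Lemma \ref{track}(ii) applies.

Next we show that the two solutions differ at $\chi_1$. Put
$$\zeta=\big(-i(\chi-\chi_0)/\si\big)^{1/2},\quad\re\zeta>0,\qquad\mathsf u=\zeta U/U_* .$$
By Lemma \ref{turn}(ii), $U_*=\si^{1/2}\zeta A(\si^{1/2}\zeta)$ near $\chi_0$, with $A$ holomorphic and $A(0)\ne0$. The point $\chi_1$ corresponds to $\zeta=\sqrt R$. The sides of $\mathcal P^-$ and $\mathcal P^0$ that end there correspond, respectively, to increasingly long parts of the curves
$$\zeta^2=R-s+is\qquad\text{and}\qquad\zeta^2=R-s-is,\qquad s\ge0 .$$
Along these curves $\arg\zeta\to3\pi/8$ and $\arg\zeta\to-3\pi/8$. On bounded parts of them, \eqref{ode} and \eqref{close} give
$$\frac{d\mathsf u}{d\zeta}=\zeta^2-\mathsf u^2+o(1),\qquad|\mathsf u-\zeta|\le\frac C{|\zeta|}+o(1).$$
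By the Arzel\`a--Ascoli theorem, subsequential limits of $\mathsf u$ exist on each curve. Every such limit has the form $\phi'/\phi$, where
\begin{equation}\label{weber}
\phi''=\zeta^2\phi,
\end{equation}
and $\log|\phi|=\frac12\re\zeta^2+O(\log|\zeta|)\to-\infty$ along the curve.

We use the classical asymptotics of Weber's equation \eqref{weber} (cf.\ \cite{O}). In each of the sectors $|\arg\zeta\mp\pi/2|<\pi/4$ there is a solution $\phi_\pm$, unique up to a factor, that decays exponentially in closed subsectors, and every solution independent of it grows there. So the limits are $\phi_+'/\phi_+$ for $U^-$ and $\phi_-'/\phi_-$ for $U^0$, whatever the subsequence.

The solutions $\phi_+$ and $\phi_-$ are independent. Otherwise $F(s)=\phi_+(is)$ would solve $F''=s^2F$ on $\R$ and decay at both ends, which gives $\int(|F'|^2+s^2|F|^2)=0$. Hence their logarithmic derivatives differ at $\sqrt R$, and
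\begin{equation}\label{inner}
\si^{-1/2}\Delta_U(\chi_1)\to A(0)\Big(\frac{\phi_+'}{\phi_+}-\frac{\phi_-'}{\phi_-}\Big)(\sqrt R)\ne0 .
\end{equation}

We now carry this difference to the crest. The integral of $\eps$ over $[\chi_1,0]$ is $O(\si^{1/6})$. Integrating \eqref{fast} therefore gives
$$\Delta_U(0)=\Delta_U(\chi_1)\exp\Big(\frac{-i\chi_0+O(\si^{1/6})}\si\Big),$$
where both $\Delta_U(\chi_1)$ and the exponent are continuous in $(h,g,\si)$. By \eqref{inner}, $\Delta_U(\chi_1)$ has a bounded continuous argument on $I\times J\times(0,\si_0)$, if $\si_0$ is small. Let $\Phi$ be the sum of this argument and the imaginary part of the exponent. Then $\Phi$ is a continuous argument of $\Delta_U(0)$, and $\si\Phi\to-\re\chi_0=\ell$.

If $\Phi\in\pi\mathbb Z$, then $\mu=0$ by \eqref{crest}, so $P=\si\kappa$. Since $\|u-u_*\|_2\le C\si$, the surface is still embedded and above the bed. Theorem \ref{reform} gives the solitary wave.

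For (i), let $\si_n$ be the smallest solution of $\Phi(h,g,\si)=n\pi$. It exists for all large $n$, by the Intermediate Value Theorem.

For (ii), take $I=[1/(2k_2),1/(2k_1)]$ and use $h\in I$ in place of $c$. By \eqref{units},
$$g=\frac{4\hat g}{\gamma^2\hat h}\,h,\qquad\si=\frac{4\hat\si}{\gamma^2\hat h^3}\,h^3 .$$
If $\gamma^2\hat h/\hat g$ is large, then $g$ stays in a compact subinterval of $(0,g_0)$, and $\ell$ is so close to $\pi$ that $\ell/h^3$ takes different values at the two ends of $I$. The values of $\Phi$ at the two ends then differ by at least a constant multiple of $1/\hat\si$. Each multiple of $\pi$ between them is attained, and different multiples are attained at different speeds.
\end{proof}

\begin{rem}
The argument depends on the turning point lying off the axis of symmetry of the $\chi$-plane, that is, on $\ell\ne0$, and it is the neck that provides this. The theorem therefore does not decide the irrotational question. Nor does it assert that the waves are stable, or that they are limits of the periodic waves on the curves of \cite{dB}.
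\end{rem}

\end{document}
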